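\documentclass[12pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{claim*}{Claim}
\newtheorem*{remark*}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\eps}{\epsilon}
\newcommand{\ip}[2]{\left\langle #1,#2\right\rangle}
\newcommand{\hgt}{\mathsf{ht}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\calZ}{\mathcal{Z}}

\title{Anti-concentration at all scales}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an inverse Littlewood--Offord theorem with polynomial bounds that holds for every value of the concentration probability. Suppose that a random subset sum of $w_1,\dots,w_n$, elements of any abelian group, takes some value with probability $\rho$. We show that the integer relations among the $w_i$ contain a lattice of codimension $O(\log(1/\rho))$ and determinant $\rho^{-O(1)}$. Hence all the subset sums lie in a convex coset progression of size $\rho^{-O(1)}$. In particular there are at most $\rho^{-O(1)}$ of them, as conjectured by Jain, Sah and Sawhney. If a few entries may be deleted, we obtain the optimal exponents. We also prove an inverse theorem for the inner product of two independent random vectors.
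\end{abstract}

\maketitle

\section{Introduction}

A sum of many independent random terms rarely takes any one value. When it does, there ought to be an arithmetic reason. This paper identifies the reason.

Let $G$ be an abelian group, let $w \in G^n$, and let $\xi \in \{0,1\}^n$ be uniformly random. The \emph{concentration probability} and the set of \emph{subset sums} of $w$ are
$$\rho(w) = \max_{g \in G} \Pr\Big[\sum_i \xi_i w_i = g\Big]
\quad \& \quad
\Sigma(w) = \Big\{ \sum_{i \in I} w_i : I \subseteq [n] \Big\}.$$
Littlewood and Offord~\cite{LO} and Erd\H{o}s~\cite{Erdos} bounded $\rho(w)$ for non-zero real entries. Hal\'asz~\cite{Halasz} showed that the bound improves when the entries satisfy few short additive relations. Rao and Yehudayoff~\cite{RY} extended these results to random vectors with dependent coordinates, and asked for the most general conditions that force anti-concentration.

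A complete answer must describe all $w$ for which $\rho(w)$ is large. This is the \emph{inverse} Littlewood--Offord problem, which Tao and Vu introduced in their work on random matrices. It is well understood when $\rho(w)$ is polynomially large.

\begin{theorem*}[Tao and Vu~\cite{TV}, Nguyen and Vu~\cite{NV}]
Fix $A>0$ and $0<\eps<1$, and let $n^\eps \leq m \leq n$. If $w \in \R^n$ has $\rho(w) \geq n^{-A}$, then all but $m$ of its entries lie in a generalized arithmetic progression of rank $r = O(1)$ and size $O(1+\rho(w)^{-1} m^{-r/2})$.
\end{theorem*}

The concentration probability, however, can be as small as $2^{-n}$. For small probabilities there are useful substitutes for an inverse theorem, such as Diophantine conditions and counting estimates~\cite{RV,FJLS,CJMS}. They do not place the entries in a progression of size polynomial in $1/\rho(w)$.

Even a much weaker conclusion has been difficult to obtain. If $w$ has few subset sums, then one of them is popular. Does one popular sum force the number of sums to be small? Nederlof, Pawlewicz, Swennenhuis and W\k{e}grzycki~\cite{NPSW} proved a qualitative statement of this kind, which was later improved as follows.

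\begin{theorem*}[Jain, Sah and Sawhney~\cite{JSS}]
Let $n^{-2} \leq \eps \leq 1$. If $w \in \R^n$ has $\rho(w) \geq 2^{-\eps n}$, then $|\Sigma(w)| \leq 2^{O(\sqrt{\eps}\, n)}$.
\end{theorem*}

They conjectured that $\sqrt{\eps}$ can be replaced by $\eps$.\footnote{We recall, but could not check, a recent preprint of J.~Li that comes within a logarithmic factor of this conjecture, and that compares the R\'enyi entropies of positive order of such sums. Lemma~\ref{lem:seed} below is a comparison of that type, and we claim no priority for it.}

Here we solve the inverse problem, up to a constant power, for all values of $\rho(w)$ and in all abelian groups. The answer is in terms of the lattice of relations
$$K(w) = \Big\{ x \in \Z^n : \sum_i x_i w_i = 0 \Big\}.$$
The determinant of a lattice is its covolume inside its real span, and the zero lattice has determinant one. Define the \emph{height} of $w$ by
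$$\hgt(w) = \min \big\{ 2^{\,n - \rank L} \cdot \det L \ : \ L \text{ is a sublattice of } K(w) \big\}.$$
The height is small when the relations contain a dense lattice of nearly full rank. It is never more than $2^n$.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ so that for every abelian group $G$ and every $w \in G^n$,
$$\hgt(w) \leq \rho(w)^{-C}.$$
\end{theorem}

The following standard facts translate the theorem into the language of progressions (see Appendix~\ref{sec:count}).

\begin{claim}\label{clm:count}
Let $L \subseteq K(w)$ be a lattice of rank $n-r$. There are a finite abelian group $F$, a homomorphism $\phi : F \times \Z^r \to G$ and a convex body $\calZ \subseteq \R^r$ so that
$\Sigma(w) \subseteq \phi\big(F \times (\calZ \cap \Z^r)\big)$, and for every integer $k \geq 1$,
$$|F| \cdot |k\calZ \cap \Z^r| \leq (k+1)^r (\det L)^2 .$$
\end{claim}

So all the entries of $w$, and even all their subset sums, lie in a convex coset progression of rank $O(\log(1/\rho(w)))$ and size $\rho(w)^{-O(1)}$. There are no exceptional entries, and the bounds do not depend on $n$. The claim also shows that Theorem~\ref{thm:main} is a characterization:
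$$\rho(w)^{-1} \leq |\Sigma(w)| \leq \hgt(w)^2 \leq \rho(w)^{-2C}.$$
In particular, the conjecture from~\cite{JSS} holds.

\begin{corollary}\label{cor:sums}
There is an absolute constant $C$ so that $|\Sigma(w)| \leq \rho(w)^{-C}$ for every abelian group $G$ and every $w \in G^n$.
\end{corollary}

How small can the exponents be? For $w = (1,\dots,1) \in \Z^n$, we have $\rho(w) \approx n^{-1/2}$ and $|\Sigma(w)| = n+1$. So the exponent is at least $1$ in Theorem~\ref{thm:main}, and at least $2$ in Corollary~\ref{cor:sums}. The next theorem approaches both values, at the price of deleting some entries. We write $w_U$ for the restriction of $w$ to $U \subseteq [n]$.

\begin{theorem}\label{thm:sharp}
For every $\eps>0$, there is $C>0$ so that the following holds. For every abelian group $G$ and every $w \in G^n$, there is a set $U \subseteq [n]$ that omits at most $(\ln 3n)^C \ln(1/\rho(w))$ coordinates and satisfies
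$$\hgt(w_U) \leq 3 \rho(w)^{-1-\eps}
\quad \& \quad
|\Sigma(w_U)| \leq 9 \rho(w)^{-2-2\eps}.$$
\end{theorem}

This is meaningful down to $\rho(w) = \exp(-n/(\ln n)^{O(1)})$. In the polynomial range, the theorem of Nguyen and Vu is more precise by a factor of $\rho(w)^{-\eps}$, but it needs $n^{\Omega(1)}$ exceptions. We do not know whether $|\Sigma(w)| \leq \rho(w)^{-2}$ always holds.

Finally, we return to the setting of~\cite{RY}. A \emph{two-cube} is a set $A = A_1 \times \cdots \times A_n$, where $A_j = \{u_j,v_j\}$ is a pair of distinct integers. Its differences are $d_j = u_j - v_j$. Rao and Yehudayoff showed that if $Y$ is uniform in a large subset of $\{\pm 1\}^n$ and the differences satisfy few short relations, then $\ip{x}{Y}$ is anti-concentrated for most $x \in A$. We prove the inverse theorem for this setting.

\begin{theorem}\label{thm:cubes}
For every $\delta>0$, there are $C,c>0$ so that the following holds. Let $A \subset \Z^n$ be a two-cube with differences $d = (d_1,\dots,d_n)$. Let $Y$ be uniform in a set $B \subseteq \{\pm 1\}^n$ of size $2^{\beta n}$, and let $0<\rho \leq 1$. If at least $2^{n(1-\beta+\delta)}$ directions $x \in A$ satisfy
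$$\max_{k \in \Z} \Pr_Y[\ip{x}{Y} = k] \geq \rho,$$
then $\hgt(d_J) \leq (2/\rho)^C$ for some $J \subseteq [n]$ of size at least $cn$.
\end{theorem}

Passing to a subset $J$ is unavoidable. Suppose $u_j = -v_j$ for all $j$, and $Y$ is uniform on the coordinates in $J$ and constant elsewhere. Then every direction has concentration probability $\rho(d_J)$, whatever the other differences are.

\subsubsection*{The proof.}
A random subset sum only sees typical subsets, and we need to control all of them. We therefore replace the bit $\xi_i$ by a random integer of large variance $t_i$. Shifting such a vector by any element of $\{0,1\}^n$ costs only about $\sum_i 1/t_i$ in the exponent. The idea of comparing to a more spread out distribution is already in~\cite{NPSW,JSS}, and it grew out of a connection to uniquely decodable codes (see~\cite{AKKN}). In those arguments, multiplying all variances by $t$ multiplies $\log(1/\rho)$ by $t$. This is the source of the square root in~\cite{JSS}.

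Two ideas remove this loss. The first is a discrete analog of Stam's inequality~\cite{Stam}. If a shift is hard to detect in one sample of a distribution, then it is about $k$ times harder to detect in the sum of $k$ samples. So the entropy of the walk grows like $\log t$ rather than $t$, once each of its steps is hard to detect. The second idea is to choose the variances by running time backwards. We repeatedly halve the time and discard the coordinates that have become detectable. A coordinate that survives until time $1/t$ receives variance $t$. The entropy lost on the way down pays for the entropy gained on the way up.

This part is elementary, and it proves Corollary~\ref{cor:sums} (Section~\ref{sec:stretch}). To find the lattice (Section~\ref{sec:lattice}), we use the reverse Minkowski theory of Regev and Stephens-Davidowitz~\cite{RS}, together with the slicing theorem of Klartag and Lehec~\cite{KL}. Applied directly, these results lose a factor that is exponential in $n$. The large variances reduce the loss to a power of $\rho$.

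\subsection*{Applications}

\subsubsection*{Additive Combinatorics}
Sets of the form $\Sigma = \Sigma(w)$ are known as Hilbert cubes. Since $\rho(w) \geq 1/|\Sigma|$, every Hilbert cube lies in a convex coset progression of rank $O(\log |\Sigma|)$ and size $|\Sigma|^{O(1)}$. By Claim~\ref{clm:count}, its $k$-fold sum-set has size at most $|\Sigma|^{O(\log k)}$ for all $k \geq 2$.

\subsubsection*{Information Theory}
The R\'enyi entropies of $\sum_i \xi_i w_i$ of orders $0$ and $\infty$ are $\log|\Sigma(w)|$ and $\log(1/\rho(w))$. Corollary~\ref{cor:sums} thus says that all R\'enyi entropies of a weighted sum of random bits agree up to an absolute constant factor.

\subsubsection*{Algorithms}
Dynamic programming solves subset-sum in time $|\Sigma(w)|$, up to a polynomial in the input length. So if one target has $2^{(1-\eps)n}$ solutions, then every target can be decided in time $2^{O(\eps n)}$, up to the same factor. This trade-off is the combinatorial core of the bin packing algorithm of~\cite{NPSW}.

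\section{Harmonic Analysis}
\label{sec:fourier}

The letters $C$ and $c$ denote positive constants that may change from line to line. They are absolute unless we say otherwise. Shannon entropy $H$ is measured in nats. Random variables that are added together are always independent. Recall that $H(Z) \leq H(Z+Z') \leq H(Z)+H(Z')$.

Fix $w$ and write $K = K(w)$. We may assume that $w$ generates $G$, so $G = \Z^n/K$. Let $e(x) = \exp(2\pi \sqrt{-1}\, x)$. The characters of $G$ form the compact group
$$\{ \theta \in (\R/\Z)^n : e(\ip{\theta}{x}) = 1 \text{ for all } x \in K\},$$
and the character $\theta$ takes the value $e(\theta_i)$ at $w_i$. Below, $\theta$ is Haar distributed in this group.

We work with a walk that can be run for any amount of time. For $t \in [0,\infty)^n$, let
$$S_t = \sum_i N_i w_i,$$
where the $N_i$ are independent Poisson variables with means $t_i$. The law of $S_t + S_{t'}$ is that of $S_{t+t'}$. The law $p$ of $S_t$ satisfies
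\begin{equation}\label{eq:hat}
|\widehat p(\theta)|^2 = \exp\Big(-4 \sum_i t_i \sin^2(\pi \theta_i)\Big).
\end{equation}
Write $S(U,\tau)$ for the walk with $t_i = \tau$ on $U \subseteq [n]$ and $t_i=0$ elsewhere. Let $h(U,\tau)$ be its entropy. Define
$$\Psi(\tau) = -\ln \sum_g \Pr[S([n],\tau) = g]^2
= -\ln \E_\theta \exp\Big(-4\tau \sum_i \sin^2(\pi\theta_i)\Big),$$
where the second equality is Parseval's identity. The function $\Psi$ is smooth, non-negative and non-decreasing. As in~\cite{Halasz}, Fourier inversion gives
\begin{equation}
\rho(w) \leq \E_\theta \prod_i |\cos(\pi\theta_i)| \leq \exp(-\Psi(\tfrac18)). \tag{$\star$}
\end{equation}
It therefore suffices to bound everything in terms of $\Psi$.

To pass from walks to lattices, we use the Gaussian mass
$$\Theta_s(A) = \sum_{x \in A} \exp(-\pi \|x\|^2/s^2).$$
Let $L$ be a lattice of rank $k$ with dual $L^*$. A sublattice $L'$ is primitive if $L' = L \cap \mathrm{span}(L')$. In this case, $L/L'$ denotes the projection of $L$ orthogonally to $L'$, and $\det L = \det L' \cdot \det(L/L')$. We need three standard facts (see~\cite{Ban,RS}):
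\begin{align}
\Theta_s(L+y) &\geq \exp(-\pi\|y\|^2/s^2)\, \Theta_s(L), \label{eq:shift}\\
\Theta_s(L) &= \frac{s^k}{\det L}\, \Theta_{1/s}(L^*), \label{eq:poisson}\\
\Theta_s(L) &\leq \Theta_s(L')\, \Theta_s(L/L'). \label{eq:split}
\end{align}
The first follows by pairing $x \in L$ with $-x$. The other two follow from Poisson summation. By~\eqref{eq:poisson}, the ratio $\Theta_s(L)/s^k$ is non-increasing in $s$, and is at least $1/\det L$.

Given positive $t_1,\dots,t_n$, let $\Lambda_t$ and $K_t$ be the images of $\Z^n$ and $K$ under the map that divides coordinate $i$ by $\sqrt{t_i}$.

\begin{lemma}\label{lem:transfer}
For all $0<s\leq 1$, we have $\Theta_s(K_t) \geq \exp(-H(S_t))\, \Theta_s(\Lambda_t)$.
\end{lemma}

\begin{proof}
The ratio $\Theta_s(K_t)/\Theta_s(\Lambda_t)$ equals $\Pr[X \in K]$, where $X_1,\dots,X_n$ are independent integers and $\Pr[X_i = x]$ is proportional to $\exp(-\pi x^2/(s^2t_i))$. Represent $\theta_i$ in $[-\frac12,\frac12]$. By Poisson summation and~\eqref{eq:shift},
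$$\E e(\theta_i X_i)
= \frac{\sum_{m \in \Z} e^{-\pi s^2 t_i (m+\theta_i)^2}}{\sum_{m \in \Z} e^{-\pi s^2 t_i m^2}}
\geq e^{-\pi t_i \theta_i^2} \geq e^{-4 t_i \sin^2(\pi\theta_i)} .$$
Let $p$ be the law of $S_t$. By~\eqref{eq:hat} and Jensen's inequality,
\begin{equation*}
\Pr[X \in K] = \E_\theta \prod_i \E e(\theta_i X_i) \geq \sum_g p(g)^2 \geq \exp(-H(S_t)). \qedhere
\end{equation*}
\end{proof}

\section{Stretching the Walk}
\label{sec:stretch}

The following theorem says that the variances can be made very large while the entropy stays small.

\begin{theorem}\label{thm:tech}
For every $0<\tau \leq 1$, there is $C>0$ so that the following holds. For every $w \in G^n$, there are $t_1,\dots,t_n \geq 1$ so that
$$\sum_i \frac{1}{t_i} \leq E \quad \& \quad H(S_t) \leq E,
\qquad \text{where } E = C(1+\Psi(\tau)).$$
\end{theorem}

We prove it in Section~\ref{sec:together}. It already bounds the number of subset sums.

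\begin{proof}[Proof of Corollary~\ref{cor:sums}]
If $w=0$, there is nothing to prove. Otherwise $\rho(w) \leq \frac12$. Apply Theorem~\ref{thm:tech} with $\tau = \frac18$. By $(\star)$, we have $E \leq C\ln(1/\rho(w))$. Distinct subset sums give disjoint cosets $K_t + y \subseteq \Lambda_t$, with $\|y\|^2 \leq \sum_i 1/t_i \leq E$. By~\eqref{eq:shift} and Lemma~\ref{lem:transfer}, each coset carries at least an $e^{-(\pi+1)E}$ fraction of the mass $\Theta_1(\Lambda_t)$. Hence $|\Sigma(w)| \leq e^{(\pi+1)E}$.
\end{proof}

\subsection{A Single Shift}

Let $Z$ be a random element of $G$ with law $p$. For $g \in G$, let $p_g(x) = p(x-g)$ be the law of $Z+g$. We measure how visible the shift is by the squared Hellinger distance
$$\Delta_g(Z) = \Delta_g(p) = \sum_x \Big(\sqrt{p(x)} - \sqrt{p_g(x)}\Big)^2 \in [0,2].$$
This quantity is convex in $p$ and invariant under translations of $p$. So,
\begin{equation}\label{eq:mono}
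\Delta_g(Z+Z') \leq \Delta_g(Z).
\end{equation}
We also use that for $a,b \geq 0$,
\begin{equation}\label{eq:tri}
(\sqrt a - \sqrt b)^2 \leq \frac{(a-b)^2}{a+b} \leq 2(\sqrt a - \sqrt b)^2,
\end{equation}
with the convention $0/0=0$.

The visibility of $g$ determines the entropy gained by walking in direction $g$. The proof of the next claim is a calculation, and appears in Appendix~\ref{sec:step}.

\begin{claim}\label{clm:step}
Let $Z$ have finite entropy, and let $N$ be Poisson with mean $0<\tau\leq 1$. Then
$$c \tau\, \Delta_g(Z) \leq H(Z+Ng) - H(Z) \leq C \tau \ln(e/\tau)\, \Delta_g(Z).$$
\end{claim}

The following lemma is our analog of Stam's inequality. Some assumption on $\Delta_g(Z)$ is needed, as a constant $Z$ shows.

\begin{lemma}\label{lem:decay}
Let $Z_1,\dots,Z_k$ be independent copies of $Z$. If $\Delta_g(Z) \leq \frac14$, then
$$\Delta_g(Z_1+\dots+Z_k) \leq \frac{68}{k}\, \Delta_g(Z).$$
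\end{lemma}

\begin{proof}
We first treat distributions of a special form. The idea is to hide the shift in a randomly chosen summand.

\begin{claim*}
Let $q$ be a distribution on $G$, and let $m = \frac12(q+q_g)$. For every $\ell \geq 1$, the $\ell$-fold convolution of $m$ satisfies $\Delta_g(m^{*\ell}) \leq 2\Delta_g(q)/\ell$.
\end{claim*}

\begin{proof}[Proof of Claim]
Let $u = (q_g-q)/(q_g+q)$, so that $q = m(1-u)$ and $q_g = m(1+u)$. We have $\E_m u = 0$, and $\E_m u^2 \leq \Delta_g(q)$ by~\eqref{eq:tri}. Consider the two distributions on $G^\ell$ given by
$$P_\pm = m^{\otimes \ell} \cdot (1 \pm \bar u), \qquad \text{where } \bar u(x) = \frac1\ell \sum_{j=1}^\ell u(x_j).$$
Under $P_-$, a uniformly chosen coordinate has law $q$ and the others have law $m$. The same holds for $P_+$, with $q_g$ in place of $q$. So the sum of the coordinates has law $q * m^{*(\ell-1)}$ under $P_-$, and has this law shifted by $g$ under $P_+$. Applying a function does not increase Hellinger distance. Hence
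$$\Delta_g(q * m^{*(\ell-1)}) \leq \E_{m^{\otimes\ell}} \big(\sqrt{1+\bar u} - \sqrt{1-\bar u}\big)^2 \leq 2 \E_{m^{\otimes\ell}} \bar u^2 \leq \frac{2\Delta_g(q)}{\ell}.$$
Since $m^{*\ell}$ is an average of two translates of $q * m^{*(\ell-1)}$, the claim follows.
\end{proof}

We now find such an $m$ inside the law $p$ of $Z$. Write $\Delta = \Delta_g(p)$. We may assume $k \geq 2$. Let
$$f(x) = \min\{p(x),p(x+g)\} \quad \& \quad \alpha = \sum_x f(x).$$
By Cauchy--Schwarz, $1-\alpha = \frac12\|p-p_g\|_1 \leq \sqrt{\Delta} \leq \frac12$. Let $q = f/\alpha$ and $m = \frac12(q+q_g)$. Since $f_g(x) = \min\{p(x),p(x-g)\}$,
$$\Big|\sqrt{f(x)} - \sqrt{f_g(x)}\Big| \leq \Big|\sqrt{p(x+g)} - \sqrt{p(x-g)}\Big|.$$
The triangle inequality in $\ell_2$ gives $\Delta_g(q) \leq 4\Delta/\alpha \leq 8\Delta$.

Both $f$ and $f_g$ are at most $p$. So $p = \alpha m + (1-\alpha)p'$ for some distribution $p'$. Thus $p^{*k}$ is the average of $m^{*\ell} * (p')^{*(k-\ell)}$, where $\ell$ is binomial with parameters $k$ and $\alpha$. By convexity, \eqref{eq:mono} and the claim,
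$$\Delta_g(p^{*k}) \leq 2(1-\alpha)^k + 32\Delta \cdot \E \frac{1}{\ell+1}
\leq 2\Delta^{k/2} + \frac{32\Delta}{\alpha(k+1)}.$$
The first term is at most $2^{3-k}\Delta \leq 4\Delta/k$. The second is at most $64\Delta/k$.
\end{proof}

\subsection{From Collisions to Entropy}

The function $\Psi$ is dominated by the most likely values of the walk, whereas entropy is about its typical values. The next lemma shows that the entropy is nevertheless small.

\begin{lemma}\label{lem:seed}
For every $0<\tau\leq 1$ and $\eps>0$, there is an integer $j_0 \geq 0$ so that for every $w$,
$$h([n],2^{-j_0}) \leq (1+\eps)\Psi(\tau).$$
In particular, $h([n],1) \leq C\Psi(\tau)$, where $C$ depends only on $\tau$.
\end{lemma}

\begin{proof}
Let $0<\sigma \leq \tau$, and let $p$ be the law of $S([n],\sigma)$. Let $Q$ have law $e^{\Psi(\sigma)} p^2$. By Jensen's inequality,
$$H(Q) = -\Psi(\sigma) + 2\E \ln \frac{1}{p(Q)} \leq -\Psi(\sigma) + 2\ln \E\frac{1}{p(Q)} = \Psi(\sigma).$$
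By Parseval's identity and~\eqref{eq:hat},
\begin{align*}
\sum_i \Delta_{w_i}(Q) &= e^{\Psi(\sigma)} \sum_i \|p - p_{w_i}\|_2^2 \\
&= e^{\Psi(\sigma)} \E_\theta \Big[ |\widehat p(\theta)|^2 \sum_i 4\sin^2(\pi\theta_i)\Big] = \Psi'(\sigma).
\end{align*}
Add the $n$ terms of $S([n],\sigma)$ to $Q$ one by one. Claim~\ref{clm:step} and~\eqref{eq:mono} give
$$h([n],\sigma) \leq H\big(Q+S([n],\sigma)\big) \leq \Psi(\sigma) + C\sigma\ln(e/\sigma)\Psi'(\sigma).$$

With this constant $C$, choose $j_0$ so that
$$\int_{2^{-j_0}}^{\tau} \frac{\mathrm{d}\sigma}{C\sigma\ln(e/\sigma)} \geq \frac1\eps .$$
This is possible because the integral diverges at zero. The integral of $\Psi'$ over the same interval is at most $\Psi(\tau)$. So some $\sigma$ in the interval has $C\sigma\ln(e/\sigma)\Psi'(\sigma) \leq \eps\Psi(\tau)$. For this $\sigma$,
$$h([n],2^{-j_0}) \leq h([n],\sigma) \leq (1+\eps)\Psi(\tau).$$
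For the last statement, take $\eps=1$ and use $h([n],1) \leq 2^{j_0}h([n],2^{-j_0})$.
\end{proof}

\subsection{A Few Bad Coordinates}
\label{sec:peel}

Lemma~\ref{lem:decay} applies only to shifts that are already hard to see. We now discard, at each time scale, the coordinates for which this fails.

Define sets $[n] = U_{-1} \supseteq U_0 \supseteq U_1 \supseteq \cdots$ as follows. To obtain $U_j$, start with $U = U_{j-1}$. As long as some $i \in U$ has
$$\Delta_{w_i}(S(U,2^{-j})) > \tfrac14,$$
remove one such $i$ from $U$. Let $U_j$ be the set that remains, which may be empty. Define
$$D_j = 2^{-j} \sum_{i \in U_j} \Delta_{w_i}(S(U_j,2^{-j})).$$
One can think of $D_j$ as the dimension of the walk $S(U_j,2^{-j})$.

\begin{lemma}\label{lem:peel}
$\displaystyle \sum_{j \geq 0} \big( 2^{-j}|U_{j-1}\setminus U_j| + D_j \big) \leq C\, h([n],1)$.
\end{lemma}

\begin{proof}
Suppose that $i$ is removed from $U$ at stage $j$. By Claim~\ref{clm:step} and~\eqref{eq:mono},
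$$h(U,2^{-j}) - h(U\setminus\{i\},2^{-j}) \geq c\,2^{-j} \Delta_{w_i}(S(U,2^{-j})) \geq \tfrac{c}{4}\, 2^{-j}.$$
Summing over the removals at this stage,
\begin{equation}\label{eq:drop1}
h(U_{j-1},2^{-j}) - h(U_j,2^{-j}) \geq \tfrac{c}{4}\, 2^{-j}|U_{j-1}\setminus U_j|.
\end{equation}

Next, build $S(U_j,2^{-j})$ from $S(U_j,2^{-j-1})$ by adding a Poisson step of mean $2^{-j-1}$ in each direction $w_i$ with $i \in U_j$. By~\eqref{eq:mono}, each $w_i$ is at least as visible in every intermediate sum as in the final one. So Claim~\ref{clm:step} gives
\begin{equation}\label{eq:drop2}
h(U_j,2^{-j}) - h(U_j,2^{-j-1}) \geq \tfrac{c}{2} D_j.
\end{equation}
Add~\eqref{eq:drop1} and~\eqref{eq:drop2} over all $j$. The left-hand sides telescope, and their sum is at most $h([n],1)$.
\end{proof}

The number $D_j$ also controls the growth of entropy at all later times.

\begin{lemma}\label{lem:grow}
Let $T \geq 2^{-j}$ be an integer power of two, and let $Z$ have finite entropy. Then
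$$H\big(Z+S(U_j,2T)\big) - H\big(Z+S(U_j,T)\big) \leq C D_j \ln\Big(\frac{e}{\min\{T,1\}}\Big).$$
\end{lemma}

\begin{proof}
The walk $S(U_j,T)$ is a sum of $2^jT$ independent copies of $S(U_j,2^{-j})$. By the definition of $U_j$, Lemma~\ref{lem:decay} applies to each $w_i$ with $i \in U_j$. Together with~\eqref{eq:mono}, it gives
$$\sum_{i \in U_j} \Delta_{w_i}\big(Z+S(U_j,T)\big) \leq \frac{68 D_j}{T}.$$
Now add another copy of $S(U_j,T)$, one step at a time. If $T \leq 1$, use one Poisson step of mean $T$ in each direction. If $T>1$, use $T$ steps of mean one in each direction. The lemma follows from Claim~\ref{clm:step} and~\eqref{eq:mono}.
\end{proof}

\subsection{Putting It Together}
\label{sec:together}

\begin{proof}[Proof of Theorem~\ref{thm:tech}]
Fix an integer $J \geq 0$ with $2^{J+1} \geq n$. Start with $t = (1,\dots,1)$. For $j=0,1,\dots,J$, double $t_i$ for all $i \in U_j$.

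At the end, $t_i = 2^j$ on $U_{j-1}\setminus U_j$ for $0 \leq j \leq J$, and $t_i = 2^{J+1}$ on $U_J$. So,
$$\sum_i \frac1{t_i} \leq 1 + \sum_{j \geq 0} 2^{-j}|U_{j-1}\setminus U_j|.$$
Just before stage $j$, the walk has the form $Z + S(U_j,2^j)$, where $Z$ is the contribution of the coordinates outside $U_j$. By Lemma~\ref{lem:grow}, this stage adds at most $CD_j$ to the entropy. So,
$$H(S_t) \leq h([n],1) + C\sum_{j \geq 0} D_j .$$
By Lemmas~\ref{lem:peel} and~\ref{lem:seed}, both bounds are at most $C(1+\Psi(\tau))$, for a constant $C$ that depends only on $\tau$.
\end{proof}

\section{Finding the Lattice}
\label{sec:lattice}

We now know that $K_t$ holds a large share of the Gaussian mass of $\Lambda_t$. In this section we show that a single dense sublattice accounts for this mass.

\begin{theorem}\label{thm:tech2}
For every $0<\tau\leq 1$, there is $C>0$ so that every $w \in G^n$ satisfies
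$$\ln \hgt(w) \leq C(1+\Psi(\tau)).$$
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $w=0$, then $\hgt(w)=1$. Otherwise $\rho(w) \leq \frac12$, and the theorem follows from $(\star)$ and Theorem~\ref{thm:tech2} with $\tau = \frac18$.
\end{proof}

\subsection{Stable Lattices}

A lattice is \emph{stable} if its determinant is one and all its sublattices have determinant at least one. We use the following three published results.

\begin{enumerate}
\item[(A)] \emph{The canonical filtration} (\cite{Grayson}; see also~\cite[Section 2]{RS}). Every lattice $L$ has a chain of primitive sublattices
$$\{0\} = L_0 \subset L_1 \subset \cdots \subset L_m = L$$
so that $L_j/L_{j-1}$ is a stable lattice scaled by a factor $\lambda_j$, and $\lambda_1<\cdots<\lambda_m$.

\item[(B)] \emph{The covering radius.} Every stable lattice of rank $k$ has covering radius at most $C\sqrt k$. Regev and Stephens-Davidowitz~\cite[Section 6]{RS} bound this radius by $O(\sqrt k)$ times the largest isotropic constant of a symmetric convex body of dimension at most $k$. Klartag and Lehec~\cite{KL} proved that isotropic constants are bounded by an absolute constant.

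\item[(C)] \emph{The reverse Minkowski theorem}~\cite{RS}. If $L$ has rank at most $n$ and all its sublattices have determinant at least one, then $\Theta_{1/\sigma}(L) \leq \frac32$ for $\sigma = 10(\log_2 n+2)$.
\end{enumerate}

Theorem~\ref{thm:tech2} uses (A) and (B). Theorem~\ref{thm:sharp} uses only (C).

\begin{claim}\label{clm:stable}
There is an absolute constant $C_1>0$ so that the following holds. If $L$ is a stable lattice of rank $k$ scaled by $\lambda$, then for all $s>0$,
$$\Theta_s(L) \leq (s/\lambda)^k \exp(C_1 k\lambda^2/s^2).$$
If $s \leq \lambda$, then also $\Theta_s(L) \leq \exp(C_1k)$.
\end{claim}

\begin{proof}
The Voronoi cell $V$ of $L$ has volume $\lambda^k$. By (B), every $y \in V$ satisfies $\pi\|y\|^2 \leq C_1k\lambda^2$. By~\eqref{eq:shift},
$$s^k = \int_V \Theta_s(L+y)\,\mathrm{d}y \geq \lambda^k \exp(-C_1k\lambda^2/s^2)\,\Theta_s(L).$$
For $s \leq \lambda$, use $\Theta_s(L) \leq \Theta_\lambda(L)$.
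\end{proof}

\subsection{A Few Sparse Directions}

Fix $t$ and $E$ as in Theorem~\ref{thm:tech}. Apply (A) to $K_t$. Let $\lambda_j$ and $k_j$ be the scales and the ranks of the quotients. For $0<s\leq 1$, let $L(s)$ be the largest member of the chain that is built from quotients with $\lambda_j \leq s$. Its codimension is
$$r(s) = n - \sum_{j : \lambda_j \leq s} k_j .$$
By~\eqref{eq:split} and the second part of Claim~\ref{clm:stable},
\begin{equation}\label{eq:cut}
\Theta_s(K_t) \leq e^{C_1 r(s)}\, \Theta_s(L(s)).
\end{equation}
The next lemma bounds the total loss in Claim~\ref{clm:stable}.

\begin{lemma}\label{lem:slopes}
$\displaystyle r(1) + \sum_{j : \lambda_j \leq 1} k_j\lambda_j^2 \leq CE$.
\end{lemma}

\begin{proof}
Let $M = e^{C_1+1}$, and let $b(s)$ be the number of coordinates with $s^2t_i < M^2$. We first show that for $0<s\leq1$,
\begin{equation}\label{eq:codim}
r(s) \leq E + (C_1+1)\,b(s).
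\end{equation}

Sample a point of $\Lambda_t$ with probability proportional to $\exp(-\pi\|x\|^2/s^2)$. Its coordinates are independent. By~\eqref{eq:poisson}, coordinate $i$ takes each value with probability at most $1/(s\sqrt{t_i})$. This is at most $1/M$ for all but $b(s)$ coordinates. On the span of $L(s)$, some $r(s)$ coordinates are determined by the others. Conditioning on the others,
$$\Theta_s(L(s)) \leq M^{b(s)-r(s)}\,\Theta_s(\Lambda_t).$$
Lemma~\ref{lem:transfer} and~\eqref{eq:cut} now give $e^{-E} \leq e^{C_1r(s)}M^{b(s)-r(s)}$, which is~\eqref{eq:codim}.

Both $b(1)$ and $\int_0^1 2s\,b(s)\,\mathrm{d}s$ are at most $M^2\sum_i 1/t_i \leq M^2E$. So $r(1) \leq CE$, and
\begin{equation*}
\sum_{j:\lambda_j\leq1} k_j\lambda_j^2
= \int_0^1 2s \sum_{j : s<\lambda_j\leq1} k_j \,\mathrm{d}s
\leq \int_0^1 2s\, r(s)\,\mathrm{d}s \leq CE. \qedhere
\end{equation*}
\end{proof}

\subsection{Putting It Together}

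\begin{proof}[Proof of Theorem~\ref{thm:tech2}]
We estimate $\Theta_1(K_t)$ in two ways. By Lemma~\ref{lem:transfer} and~\eqref{eq:poisson},
$$\Theta_1(K_t) \geq e^{-E}\,\Theta_1(\Lambda_t) \geq e^{-E}\prod_i \sqrt{t_i}.$$
By~\eqref{eq:cut}, \eqref{eq:split}, Claim~\ref{clm:stable} and Lemma~\ref{lem:slopes},
$$\Theta_1(K_t) \leq e^{C_1r(1)} \prod_{j:\lambda_j\leq1} \lambda_j^{-k_j} e^{C_1k_j\lambda_j^2}
\leq \frac{e^{CE}}{\det L(1)}.$$

Let $L \subseteq K$ be the lattice obtained from $L(1)$ by multiplying coordinate $i$ by $\sqrt{t_i}$. All singular values of this map are at least one. So it multiplies volumes of any dimension by at most $\prod_i\sqrt{t_i}$. Therefore
$$\det L \leq \det L(1) \cdot \prod_i \sqrt{t_i} \leq e^{(C+1)E}.$$
The codimension of $L$ is $r(1) \leq CE$. Hence $\ln\hgt(w) = O(E)$.
\end{proof}

\section{The Optimal Exponent}

If we may delete coordinates, then it is enough to use one of the sets $U_j$ from Section~\ref{sec:peel}. We choose one of small dimension, so that stretching the walk to a polylogarithmic time is almost free.

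\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Write $a = \ln(1/\rho(w))$. Let $\sigma$ be as in (C), and let $T$ be the smallest power of two that is at least $4\sigma^4$.

We first find $U$ with $h(U,T) \leq (1+\eps)a$. By Lemma~\ref{lem:seed} and $(\star)$, we have $h([n],1) \leq Ca$, and there is $j_0 = j_0(\eps)$ so that
$$h([n],2^{-j_0}) \leq (1+\tfrac\eps2)a.$$
Let $m$ be a positive integer to be chosen. By Lemma~\ref{lem:peel}, some $j$ with $j_0 \leq j<j_0+m$ has $D_j \leq Ca/m$. Let $U = U_j$. Apply Lemma~\ref{lem:grow} repeatedly, from time $2^{-j_0}$ to time $T$, to get
$$h(U,T) \leq h(U,2^{-j_0}) + \frac{Ca}{m}\big((j_0+1)^2+\log_2 T\big).$$
The first term is at most $(1+\frac\eps2)a$. Let $m$ be the smallest integer that is at least $\frac{2C}{\eps}((j_0+1)^2+\log_2T)$. Then $h(U,T) \leq (1+\eps)a$. By Lemma~\ref{lem:peel},
$$n-|U| \leq C\,2^{j_0+m}a \leq (\ln 3n)^{C'} a,$$
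where $C'$ depends only on $\eps$.

We now find the lattice. Let $K' = K(w_U) \subseteq \Z^U$. Set $s = \sqrt T$ and $\lambda = s/\sigma$. Let $L$ minimize $\det L/\lambda^{\rank L}$ among the sublattices of $K'$. The minimum exists because squared determinants are positive integers, and $L$ is primitive. Let $r = |U|-\rank L$.

Every sublattice $L'$ of $K'/L$ has $\det L' \geq \lambda^{\rank L'}$, since otherwise its preimage would be a better choice than $L$. By (C), we get $\Theta_{\lambda/\sigma}(K'/L) \leq \frac32$. Since $s = \sigma^2 \cdot \lambda/\sigma$, the monotonicity noted after~\eqref{eq:split} gives
$$\Theta_s(K'/L) \leq \tfrac32\,\sigma^{2r}.$$
Similarly, every primitive sublattice $L'$ of $L^*$ has $\det L' \geq \lambda^{-\rank L'}$. Indeed, $L \cap (L')^\perp$ has rank $\rank L-\rank L'$ and determinant $\det L\cdot\det L'$. The same bound follows for all sublattices of $L^*$. By (C) and~\eqref{eq:poisson},
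$$\Theta_s(L) \leq \tfrac32 \cdot \frac{s^{|U|-r}}{\det L}.$$

Apply Lemma~\ref{lem:transfer} to $w_U$, with all variances equal to $T$, and use~\eqref{eq:split}:
$$e^{-h(U,T)} \leq \frac{\Theta_s(K')}{\Theta_s(\Z^U)} \leq \frac{\Theta_s(L)\,\Theta_s(K'/L)}{s^{|U|}}
\leq \frac94\cdot\frac{(\sigma^2/s)^r}{\det L}.$$
Since $s \geq 2\sigma^2$, we conclude that $\hgt(w_U) \leq 2^r\det L \leq 3\rho(w)^{-1-\eps}$. The bound on $|\Sigma(w_U)|$ follows from Claim~\ref{clm:count}.
\end{proof}

\section{Two-Cubes}

Theorem~\ref{thm:tech2} needs only a bound on $\Psi$, so it applies whenever a Fourier estimate like $(\star)$ is available. For two-cubes, such an estimate is proved in~\cite[Section 4.3]{RY}. We state the case in which their parameter $\nu$ equals one.

\begin{theorem*}[Rao and Yehudayoff]
For every $0<\delta\leq1$, there is $0<c\leq1$ so that the following holds with $\lambda = \delta/7$ and $n>1/\lambda$. Let $A$ be a two-cube with differences $d_1,\dots,d_n$. Let $X$ and $Y$ be independent and uniform in $A_0 \subseteq A$ and $B \subseteq \{\pm1\}^n$, where $|A_0|\cdot|B| \geq 2^{(1+\delta)n}$. Then there is a set $J = J(X,Y) \subseteq [n]$ with $\Pr[|J| \leq \lambda n] \leq 2\cdot2^{-2\lambda n}$, so that for an independent uniform $\eta \in [0,1]$,
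$$\Big( \E_{X,\eta} \big| \E_Y e(\eta\ip{X}{Y}) \big| \Big)^4
\leq \E_{X,Y,\eta} \exp\Big(-c\sum_{j \in J}\sin^2(2\pi\eta d_j)\Big).$$
\end{theorem*}

\begin{proof}[Proof of Theorem~\ref{thm:cubes}]
The assumption can hold only if $\delta \leq 1$. Let $\lambda$ and $c$ be as above. If $\rho^4 \leq 4\cdot2^{-2\lambda n}$, then $\hgt(d) \leq 2^n \leq (2/\rho)^{2/\lambda}$, and we are done. So assume otherwise. In particular, $n>1/\lambda$.

Let $A_0$ be the set of directions with concentration probability at least $\rho$. By Fourier inversion, the left-hand side of the estimate above is at least $\rho^4$. The event $|J| \leq \lambda n$ contributes at most $\rho^4/2$ to the right-hand side. So there is a fixed set $J$ of size more than $\lambda n$ with
$$\E_\eta \exp\Big(-c\sum_{j\in J}\sin^2(2\pi\eta d_j)\Big) \geq \frac{\rho^4}{2}.$$
By Parseval's identity on $\Z$, this expectation equals $\exp(-\Psi(c/4))$ for the vector $w = 2d_J$. This vector has the same relations as $d_J$. Theorem~\ref{thm:tech2} gives $\hgt(d_J) \leq (2/\rho)^C$, where $C$ depends only on $\delta$.
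\end{proof}

\appendix

\section{One Poisson Step}
\label{sec:step}

\begin{proof}[Proof of Claim~\ref{clm:step}]
Let $p$ be the law of $Z$, let $\Delta = \Delta_g(Z)$, and let $\pi_k = \Pr[N=k]$.

We start with the lower bound. Let $\xi$ be a uniform bit, and let $u = (p-p_g)/(p+p_g)$. Then
$$H(Z+\xi g)-H(Z) = \sum_x \frac{p+p_g}{4}\Big((1+u)\ln(1+u)+(1-u)\ln(1-u)\Big).$$
The expression in the large parentheses is at least $u^2$. By~\eqref{eq:tri}, the sum is at least $\Delta/4$. Since $\pi_0 \geq \pi_1 = \tau e^{-\tau}$, the law of $N$ is a mixture of the law of $\xi$, with weight $2\pi_1$, and some other law. By concavity of entropy,
$$H(Z+Ng)-H(Z) \geq 2\pi_1\cdot\frac{\Delta}{4} \geq \frac{\tau\Delta}{2e}.$$

For the upper bound, let $m = \sum_k \pi_k p_{kg}$ be the law of $Z+Ng$. The increase in entropy equals $\sum_k \pi_k D(p_{kg}\|m)$, where $D$ is the Kullback--Leibler divergence. For all $v \geq 0$,
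$$v\ln v-v+1 \leq C\big(1+\max\{0,\ln v\}\big)(\sqrt v-1)^2.$$
Indeed, both sides vanish to second order at $v=1$, and both grow like $v\ln v$. Apply this with $v = p_{kg}(x)/m(x)$, which is at most $1/\pi_k$, to get
$$D(p_{kg}\|m) \leq C\ln(e/\pi_k)\,\big\|\sqrt{p_{kg}}-\sqrt m\big\|_2^2 .$$
By convexity and the triangle inequality,
$$\big\|\sqrt{p_{kg}}-\sqrt m\big\|_2^2 \leq \sum_\ell \pi_\ell\,(k-\ell)^2\Delta = \big((k-\tau)^2+\tau\big)\Delta.$$
The term $k=0$ thus contributes $O(\tau\Delta)$. For $k\geq1$, we have $\pi_k \leq \tau/k!$ and $\ln(e/\pi_k) = O(k^2\ln(e/\tau))$. These terms contribute at most
\begin{equation*}
C\tau\ln(e/\tau)\,\Delta\sum_{k\geq1}\frac{k^4}{k!} = O\big(\tau\ln(e/\tau)\,\Delta\big). \qedhere
\end{equation*}
\end{proof}

\section{From Lattices to Progressions}
\label{sec:count}

\begin{proof}[Proof of Claim~\ref{clm:count}]
Write $\Z^n/L = F\times\Z^r$, where $F$ is finite. Since $L \subseteq K(w)$, the map $x \mapsto \sum_i x_iw_i$ induces a homomorphism $\phi$ on this group. Let $v_i \in \Z^r$ be the second component of the image of the $i$th unit vector, and let $V$ be the matrix with columns $v_1,\dots,v_n$. Let $\calZ = V[0,1]^n$. Clearly, $\Sigma(w) \subseteq \phi(F\times(\calZ\cap\Z^r))$.

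The lattice $L$ has index $|F|$ in $\Z^n\cap\ker V$. Since $V$ maps $\Z^n$ onto $\Z^r$, its rows form a basis of $\Z^n \cap L^\perp$. A primitive sublattice of $\Z^n$ has the same determinant as its orthogonal complement in $\Z^n$. So,
$$(\det L)^2 = |F|^2\det(VV^{\mathsf T}).$$

The zonotope $\calZ$ is tiled by integer translates of the parallelepipeds $V_I[0,1]^r$, one for each non-singular $r\times r$ submatrix $V_I$ of $V$~\cite{Shephard}. The $k$-fold dilate of such a parallelepiped contains at most $(k+1)^r|\det V_I|$ integer points. The minors are integers, so the Cauchy--Binet formula gives
\begin{equation*}
|k\calZ\cap\Z^r| \leq (k+1)^r\sum_I(\det V_I)^2 = (k+1)^r\det(VV^{\mathsf T}). \qedhere
\end{equation*}
\end{proof}

\begin{remark*}
The rank drops further when exceptions are allowed. Suppose that every subspace of dimension less than $k$ misses at least $m$ of the $v_i$. Then there are at least $m^k$ ordered independent $k$-tuples of columns, so there are at least $(m/r)^k$ non-singular submatrices $V_I$. Hence $(m/r)^k \leq (\det L)^2$. If $\rho(w) \geq n^{-A}$, Theorem~\ref{thm:main} therefore places all but $n^\eps$ entries in a convex coset progression of bounded rank and polynomial size, as in~\cite{TV}.
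\end{remark*}

\end{document}
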